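\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\HH}{\mathrm H}
\newcommand{\hh}{\mathrm h}
\newcommand{\m}{\mathbf m}
\newcommand{\M}{\mathbf M}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\title{Large deviations for convex regression with Gaussian design:\\
an entropic max--min formula and the error exponent of the Lasso}
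\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study regularized M-estimators in the linear model with Gaussian design, when the numbers of observations and of unknowns are proportional and the noise has a Gaussian component. The loss and the penalty are separable and convex, but need be neither smooth nor strongly convex. We prove a full large deviation principle for the empirical laws of the estimator and of the residuals. The rate function is the value of a two-parameter max--min problem involving relative entropies. For the quadratic loss, we deduce a finite-dimensional formula for the exponent of the squared error. For the Lasso, we show that this exponent is exactly logarithmic beyond a threshold, past which the excess error condenses on a vanishing fraction of the coordinates. We also prove a replica-symmetric formula for the exponential moments of the optimal cost.
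\end{abstract}

{\small Keywords: Large deviations, Lasso, M-estimation, Kac--Rice formula, Relative entropy.}

\tableofcontents

\section{Introduction}

In this work we compute, on the exponential scale, the probability that a high-dimensional convex regression estimator behaves atypically.

\paragraph{Formulation of the problem.}
Let $A$ be an $n\times p$ matrix with independent $\mathcal N(0,1/p)$ entries, and let $w$ be an independent standard Gaussian vector in $\R^n$. We let $p\to\infty$ with $n/p\to\delta\in(0,\infty)$. The observation is
\[
y=A\xi+\zeta+\sigma w ,
\]
where $\sigma>0$, the signal $\xi\in\R^p$ is deterministic, and the deterministic vector $\zeta\in\R^n$ accounts for outliers or for a non-Gaussian part of the noise. Given a convex loss $\ell$ and a convex penalty $f$, the estimator $\hat\theta$ solves
\begin{equation}\label{P}\tag{P}
\Phi_p\coloneqq\min_{\theta\in\R^p}\frac1p\Bigl\{\sum_{i=1}^n\ell\bigl(y_i-(A\theta)_i\bigr)+\sum_{j=1}^pf(\theta_j)\Bigr\}.
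\end{equation}
The Lasso corresponds to $\ell(r)=r^2/2$ and $f=\lambda|\cdot|$. As $\ell$ will be finite everywhere, $\theta=\xi+x$ solves \eqref{P} if and only if there are $s\in\R^p$ and $r,\psi\in\R^n$ such that
\begin{equation}\label{Opt}\tag{Opt}
r=\sigma w-Ax,\qquad s=A^\top\psi,\qquad s_j\in\partial f(\xi_j+x_j),\qquad \psi_i\in\partial\ell(\zeta_i+r_i).
\end{equation}
We summarize a solution by its \emph{state} $\M_p=(\mu_p,Q_p,\nu_p,R_p)$, where
\begin{equation}\label{eq:state}
\begin{aligned}
\mu_p&=\frac1p\sum_j\delta_{(\xi_j,x_j,s_j)},& Q_p&=\frac1p\sum_j(x_j,s_j)^{\otimes2},\\
\nu_p&=\frac1n\sum_i\delta_{(\zeta_i,r_i,\psi_i)},& R_p&=\frac1n\sum_i(r_i,\psi_i)^{\otimes2}.
\end{aligned}
\end{equation}
In particular, the squared error $\Err_p\coloneqq|\hat\theta-\xi|^2/p$ is the first entry of the $2\times2$ matrix $Q_p$. The problem is to find a function $I$ such that $\PP(\M_p\approx\m)=\exp(-pI(\m)+o(p))$.

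\paragraph{A preview: typical behavior and least squares.}
The law of large numbers for $\M_p$ is well understood. It has been derived by approximate message passing \cite{BM,DM}, by leave-one-out arguments \cite{EK}, and by Gordon's comparison inequality \cite{St1,TAH}. In the limit there are constants $\alpha,\beta,a,b>0$ such that
\begin{equation}\label{eq:GH}
H=\frac{ax+s}{\beta},\qquad G=\frac{r+b\psi}{\alpha}
\end{equation}
are standard Gaussian variables, independent of $\xi$ and of $\zeta$ respectively. These constants solve the state evolution equations
\begin{equation}\label{eq:SE}
\alpha^2=\sigma^2+\E[x^2],\qquad\beta^2=\delta\,\E[\psi^2],\qquad b\beta=\E[Hx],\qquad a\alpha=\delta\,\E[G\psi].
\end{equation}
Rare events are easy to describe when the estimator is explicit. For ordinary least squares with $\delta>1$ and $\zeta=0$, the variable $\Err_p/\sigma^2$ is a ratio $\chi^2_p/\chi^2_{n-p+1}$ of independent chi-squared variables. Hence $\Err_p$ has rate function
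\begin{equation}\label{eq:OLS}
J(t)=\frac\delta2\ln\frac{\sigma^2+t}{\delta\sigma^2}-\frac12\ln\frac t{\sigma^2}+\frac{\delta-1}2\ln(\delta-1).
\end{equation}
See \cite{ZL} for a spectral approach to the tails of the risk of ridgeless regression.

\paragraph{First contribution: From upper bounds to a large deviation principle.}
For general losses and penalties, the available estimates are one-sided. Miolane and Montanari \cite{MM} prove exponential concentration for the Lasso, with unspecified constants. Asgari, Montanari and Saeed \cite{AMS} use the Kac--Rice formula to obtain an explicit large deviation upper bound, for smooth losses and penalties in multi-index models. They expect such bounds to be tight and leave the matching lower bound open. The earlier Kac--Rice computation of Maillard, Ben Arous and Biroli \cite{MBB} concerns smooth models and, as discussed in \cite{AMS}, relies on an assumption on the small eigenvalues of the Hessian. For non-smooth problems, Stojnic \cite{St2} found the exact exponent of one event, the success or failure of noiseless $\ell_1$ recovery.

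Theorem \ref{thm:main} gives matching upper and lower bounds for \eqref{P}, with no smoothness and no strong convexity. Roughly speaking, the cost of a state is the relative entropy of the variables \eqref{eq:GH} with respect to the Gaussian law, corrected by the difference of two squares.

As in \cite{AMS}, we apply the Kac--Rice formula to a lifted system which is linear in $A$. We keep the subgradients among the unknowns, as Zhou \cite{Zhou} does for the Lasso with fixed design, and we write the system in Minty's coordinates \cite{Minty}, in which it is Lipschitz continuous. By convexity, the formula then gives the exact density of the solution. The main point is that the Jacobian is a non-negative combination of squared minors of $A$. Its conditional expectation can therefore be bounded from both sides without any spectral estimate.

\paragraph{Second contribution: Error exponent and optimal cost of the Lasso.}
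For the quadratic loss, Corollary \ref{cor:error} expresses the rate function of $\Err_p$ through four scalar parameters. For the Lasso, Corollary \ref{cor:cond} provides constants $t_c$ and $C_\star$ such that
\[
\PP(\Err_p\ge t)=\Bigl(\frac{C_\star}{\sigma^2+t}\Bigr)^{n/2}e^{o(p)},\qquad t\ge t_c .
\]
On this event, an error of at least $t-t_c$ is carried by a vanishing fraction of the coordinates. Finally, Bartolucci, Caccioli, Caravelli and Vivo \cite{BCCV} recently computed the exponential moments of the optimal cost, for a random signal, by a saddle point method from statistical physics. Corollary \ref{cor:cost} proves a formula of this type for a fixed signal and determines which saddle point must be chosen.

\paragraph{Organization of the article.}
Section \ref{sec:not} collects the notations and two classical theorems. The large deviation principle is stated in Section \ref{sec:main} and applied to the quadratic loss in Section \ref{sec:appli}. Section \ref{sec:proof} contains its proof, except for the a priori estimates, which are in Appendix \ref{app}.

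\section{Notations}\label{sec:not}

\paragraph{Convex functions.}
For a proper lower semi-continuous convex function $\varphi$ on $\R$, we denote by $P_\varphi(u)$ the minimizer of $\theta\mapsto\varphi(\theta)+(\theta-u)^2/2$. The map $P_\varphi$ is non-decreasing and $1$-Lipschitz. The closed set $\Gamma_f=\{(\xi,x,s):s\in\partial f(\xi+x)\}$ has the bi-Lipschitz parametrization
\begin{equation}\label{eq:minty}
x=P_f(u)-\xi,\qquad s=u-P_f(u),\qquad(\xi,u)\in\R^2,
\end{equation}
with inverse $u=\xi+x+s$. In the same way, a point $(\zeta,r,\psi)$ of $\Gamma_\ell$ has coordinates $(\zeta,v)$, where $v=\zeta+r+\psi$. We fix Borel versions, with values in $[0,1]$, of
\[
D=P_f'(u)=\frac{\dd x}{\dd u},\qquad E=1-P'_\ell(v)=\frac{\dd\psi}{\dd v}.
\]
Let $\mathcal C_\varphi$ be the convex cone generated by the matrices $(d,1-d)^{\otimes2}$, where $d\in[0,1]$ runs over the limit points of $P_\varphi(u)/u$ as $|u|\to\infty$. It has a compact base, so it is closed.

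\paragraph{Spaces of states.}
We let $\mathcal X_\varphi$ be the product of the probability measures on $\Gamma_\varphi$, with the weak topology, and of the positive semi-definite $2\times2$ matrices. A state is a point $\m=(\mu,Q,\nu,R)$ of the Polish space $\mathcal X=\mathcal X_f\times\mathcal X_\ell$. To a state we attach
\[
\alpha=(\sigma^2+Q_{11})^{1/2},\qquad\beta=(\delta R_{22})^{1/2}.
\]

\paragraph{Entropies.}
We write $\HH(\cdot|\cdot)$ for the relative entropy and $\gamma$ for the standard Gaussian law. The limits of the empirical laws of $\xi$ and $\zeta$ are denoted by $\rho$ and $\rho'$. If $\mu$ has first marginal $\rho$ and a finite second moment, we set
\[
Q_\mu=\int(x,s)^{\otimes2}\dd\mu,\qquad\hh(\mu)=-\int\ln\frac{\dd\mu}{\dd\rho\,\dd u}\,\dd\mu\in[-\infty,\infty),
\]
with $\hh(\mu)=-\infty$ if the density does not exist. The pair $(\mu,Q)$ is \emph{admissible} if, in addition, $Q-Q_\mu\in\mathcal C_f$ and $\hh(\mu)>-\infty$. For such a pair and $c\in(0,\infty)^2$, we call $\mu^c$ the law of $(\xi,c_1x+c_2s)$ under $\mu$ and define
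\begin{equation}\label{eq:S}
\mathcal S(\mu,Q;c)=\HH(\mu^c\,|\,\rho\otimes\gamma)+\tfrac12\,c^\top(Q-Q_\mu)c .
\end{equation}
The same definitions apply to $(\nu,R)$, with $(\ell,\rho',v)$ in place of $(f,\rho,u)$. A state is admissible if both pairs are admissible and $\beta>0$.

\paragraph{Two classical theorems.}
\textit{Sanov's theorem with deterministic labels} \cite[Theorem 3.5]{DG}. Let $(Y_j)$ be independent with law $\varpi$ on a Polish space, and let the empirical law of the deterministic numbers $(\xi_j)_{j\le p}$ converge weakly to $\rho$. Then $\frac1p\sum_j\delta_{(\xi_j,Y_j)}$ satisfies a large deviation principle with speed $p$. The rate function is $\HH(\cdot\,|\rho\otimes\varpi)$ on measures with first marginal $\rho$, and $+\infty$ elsewhere.

\textit{Sion's theorem} \cite{Sion}. Let $X$ and $Y$ be convex subsets of topological vector spaces, with $Y$ compact. If $\mathcal L:X\times Y\to\R$ is convex and lower semi-continuous in the first variable, and concave and upper semi-continuous in the second, then $\inf_X\sup_Y\mathcal L=\sup_Y\inf_X\mathcal L$.

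\paragraph{Miscellaneous.}
The Euclidean (or Frobenius), $\ell_1$ and operator norms are $|\cdot|$, $|\cdot|_1$ and $\|\cdot\|$. Constants $C$ do not depend on $p$ and may vary from one occurrence to the next.

\section{Large deviation principle}\label{sec:main}

\paragraph{Assumptions.}
\begin{enumerate}[label=A\arabic*]
\item\label{A1} \textit{Data.} We have $\sigma>0$ and $n/p\to\delta\in(0,\infty)$. The empirical laws of $(\xi_j)_{j\le p}$ and $(\zeta_i)_{i\le n}$ converge to $\rho$ and $\rho'$ in the Wasserstein distance $W_2$.
\item\label{A2} \textit{Loss.} The function $\ell:\R\to\R$ is convex and has a unique minimizer. Moreover, $|\psi|\le C(1+|r|)$ whenever $\psi\in\partial\ell(r)$.
\item\label{A3} \textit{Penalty.} The function $f:\R\to(-\infty,+\infty]$ is convex, lower semi-continuous, finite at more than one point, and attains its minimum. If $\delta\le1$, its minimizer is unique.
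\end{enumerate}

For an admissible state $\m$ and $a,b>0$, we let
\begin{equation}\label{eq:J}
\begin{split}
\mathcal J(\m;a,b)={}&\mathcal S\Bigl(\mu,Q;\frac{(a,1)}\beta\Bigr)+\delta\,\mathcal S\Bigl(\nu,R;\frac{(1,b)}\alpha\Bigr)\\
&+\frac{(Q_{12}+\delta R_{12}-a\sigma^2)^2}{2\sigma^2\beta^2}-\frac{(\delta R_{12}+b\beta^2-a\alpha^2)^2}{2\alpha^2\beta^2}.
\end{split}
\end{equation}
The rate function is
\begin{equation}\label{eq:I}
I(\m)=\sup_{a>0}\,\inf_{b>0}\,\mathcal J(\m;a,b)\quad\text{if $\m$ is admissible},\qquad I(\m)=+\infty\quad\text{otherwise}.
\end{equation}

\paragraph{Comments and examples.}

\begin{example}
Assumption \ref{A2} covers the quadratic, Huber, absolute value and quantile losses. Assumption \ref{A3} covers, for every $\delta$, the Lasso, ridge, elastic net and convex bridge penalties, with or without sign or box constraints. It covers $f=0$ when $\delta>1$.
\end{example}

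\begin{remark}\textit{On the four terms.}
The entropies in \eqref{eq:J} are those of the variables \eqref{eq:GH}. If these variables are Gaussian, \eqref{eq:SE} holds, $Q=Q_\mu$ and $R=Q_\nu$, then $Q_{12}=b\beta^2-aQ_{11}$ and $\delta R_{12}=a\alpha^2-b\beta^2$. All four terms then vanish.
\end{remark}

\begin{remark}\textit{On the matrices.}
Second moments can escape to infinity at a finite exponential cost, which is why $Q_p$ and $R_p$ are part of the state. The last term of \eqref{eq:S} is the price of this escape. A term of the same kind appears for the uniform law on a sphere \cite{BDG}.
\end{remark}

The proofs use a second expression of $I$. We define
\begin{gather}
\mathcal G(Q,R)=\frac12\ln(2\pi\beta^2)+\frac\delta2\ln(2\pi\alpha^2)+\frac{Q_{22}}{2\beta^2}+\frac{\delta R_{11}}{2\alpha^2}+\frac{(Q_{12}+\delta R_{12})^2}{2\sigma^2\beta^2}-\frac{(\delta R_{12})^2}{2\alpha^2\beta^2},\label{eq:G}\\
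\Lambda_\mu(a)=\int\ln(1-D+aD)\,\dd\mu,\qquad\Lambda_\nu(b)=\int\ln(1-E+bE)\,\dd\nu,\nonumber\\
\Psi(a)=\Lambda_\mu(a)+\sup_{b>0}\{\delta\Lambda_\nu(b)-ab\}.\nonumber
\end{gather}

\begin{lemma}\label{lem:second}
For every admissible state, $I(\m)=\mathcal G(Q,R)-\hh(\mu)-\delta\hh(\nu)-\inf_{a>0}\Psi(a)$.
\end{lemma}

\begin{proof}
For fixed $\xi$, the map $u\mapsto c_1x+c_2s$ is bi-Lipschitz with derivative $c_1D+c_2(1-D)$. Hence
\[
\mathcal S(\mu,Q;c)=-\hh(\mu)-\int\ln\bigl(c_1D+c_2(1-D)\bigr)\dd\mu+\tfrac12\ln(2\pi)+\tfrac12c^\top Qc .
\]
The same holds for $\nu$, with $1-E$ in place of $D$. We insert these identities in \eqref{eq:J} and expand the squares, using $\alpha^2=\sigma^2+Q_{11}$ and $\beta^2=\delta R_{22}$. This gives $\mathcal J=\mathcal G-\hh(\mu)-\delta\hh(\nu)-\Lambda_\mu(a)-\delta\Lambda_\nu(b)+ab$.
\end{proof}

\paragraph{Main result.}
Let $\Omega_p$ be the event that \eqref{Opt} has exactly one solution and that this solution satisfies $\psi\ne0$. We define $\M_p$ by \eqref{eq:state} on $\Omega_p$, and give it a fixed value with $R=0$ elsewhere.

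\begin{theorem}\label{thm:main}
Under \ref{A1}--\ref{A3}, we have $\frac1p\ln\PP(\Omega_p^c)\to-\infty$. The function $I$ is non-negative and has compact sublevel sets, and for every Borel set $B\subset\mathcal X$,
\[
-\inf_{\mathring B}I\le\liminf_{p\to\infty}\frac1p\ln\PP(\M_p\in B)\le\limsup_{p\to\infty}\frac1p\ln\PP(\M_p\in B)\le-\inf_{\bar B}I .
\]
\end{theorem}

We explain here how the theorem follows from the results of Section \ref{sec:proof} and Appendix \ref{app}.

\begin{proof}
\textit{Step 1: Uniqueness and tightness.}
By Lemma \ref{lem:apriori}, for each $L$ there is $K$ such that, with probability at least $1-e^{-Lp}$, the system \eqref{Opt} has a solution with norm at most $K\sqrt p$ and with $|\psi|\ge\sqrt p/K$. By Lemma \ref{lem:KR}, such a solution is almost surely the only one. This proves the first claim. States with bounded second moments and bounded matrices form a compact set, so $(\M_p)$ is exponentially tight.

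\step{Step 2: Local bounds.}
For every $\m\in\mathcal X$, with $O$ running over the neighborhoods of $\m$,
\begin{equation}\label{eq:local}
\inf_O\limsup_{p\to\infty}\frac1p\ln\PP(\M_p\in O)\le-I(\m)\le\inf_O\liminf_{p\to\infty}\frac1p\ln\PP(\M_p\in O).
\end{equation}
The first inequality follows from Step 1 if $\beta=0$, and from Proposition \ref{prop:upper} if $\beta>0$. The second one is Proposition \ref{prop:lower}.

\step{Step 3: Conclusion.}
By \cite[Theorem 4.1.11]{DZ}, \eqref{eq:local} is a weak large deviation principle with rate function $I$. Exponential tightness turns it into a full principle with compact sublevel sets \cite[Lemma 1.2.18]{DZ}.
\end{proof}

\section{Applications to penalized least squares}\label{sec:appli}

In this section $\ell(r)=r^2/2$ and $\zeta=0$, and \ref{A1} and \ref{A3} are in force. We first eliminate $(\nu,R)$. Since $r=\psi=v/2$, we have $E=1/2$, and all the entries of an admissible $R$ equal $\beta^2/\delta$. The largest possible value of $\hh(\nu)$ is $\frac12\ln(8\pi e\beta^2/\delta)$, and it is attained by a Gaussian law. Moreover, $\sup_{b>0}\{\delta\ln(1+b)-ab\}$ equals $\delta\ln(\delta/a)-\delta+a$ if $a\le\delta$, and $0$ otherwise. As $\Lambda_\mu$ is non-decreasing, using the first expression for all $a$ does not change $\inf\Psi$.

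We now write $(Q_{12}+\beta^2)^2/(2\sigma^2\beta^2)$ as a supremum of affine functions of $Q_{12}$. By Lemma \ref{lem:second}, the minimum of $I$ for given $(\mu,Q,\beta)$ is
\begin{equation}\label{eq:Ibar}
\bar I(\mu,Q,\beta)=\frac\delta2\ln(\sigma^2+Q_{11})+\sup_{a>0,\,q\in\R}\mathcal E(\mu,Q,\beta;a,q),
\end{equation}
where
\begin{align*}
\mathcal E&=k(\beta,a,q)+\frac{Q_{22}+2qQ_{12}}{2\beta^2}+\frac12\ln(2\pi\beta^2)-\hh(\mu)-\Lambda_\mu(a),\\
k(\beta,a,q)&=\frac\delta2\ln\frac{a^2}{\delta\beta^2}+\frac\delta2+q-a-\frac{q^2\sigma^2}{2\beta^2}.
\end{align*}
The function $\mathcal E$ is strictly concave in $(\ln a,q)$. Given $a,\beta$ and a function $V$ on $\Gamma_f$, we set
\[
Z[V](\xi)=\int_\R e^{-V}\,\frac{(1-D+aD)\,\dd u}{\sqrt{2\pi}\,\beta}=\int_{\{s\in\partial f(\xi+x)\}}e^{-V}\,\frac{\dd s+a\,\dd x}{\sqrt{2\pi}\,\beta}.
\]
When $Z[V]$ is finite, we call $\mu[V]$ the law with first marginal $\rho$ whose conditional law given $\xi$ is the normalized integrand. For $V$ of quadratic growth with $\ln Z[V]\in L^1(\rho)$, and for admissible $\mu$,
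\begin{equation}\label{eq:gibbs}
\int V\dd\mu+\frac12\ln(2\pi\beta^2)-\hh(\mu)-\Lambda_\mu(a)=\HH(\mu\,|\,\mu[V])-\int\ln Z[V]\,\dd\rho .
\end{equation}
We shall use the potentials $V_{q,\eta}=(s^2+2qxs+\eta x^2)/(2\beta^2)$.

\subsection{The error exponent}

\begin{corollary}\label{cor:error}
The error $\Err_p$ satisfies a large deviation principle on $[0,\infty)$ with speed $p$ and good rate function
\begin{equation}\label{eq:Jt}
J(t)=\frac\delta2\ln(\sigma^2+t)+\inf_{\beta>0}\ \sup_{a>0,\ q,\eta\in\R}\Bigl\{k(\beta,a,q)-\frac{\eta t}{2\beta^2}-\int\ln Z[V_{q,\eta}]\,\dd\rho\Bigr\}.
\end{equation}
Let $(\xi,H)$ have law $\rho\otimes\gamma$ and let $Y=\xi+H\sqrt{(\sigma^2+t)/\delta}$. Then $J(t)=0$ if and only if there is $a>0$ such that $t=\E[(P_{f/a}(Y)-\xi)^2]$ and $a=\delta-\E[P'_{f/a}(Y)]$.
\end{corollary}

For $f=0$ we have $Z[V_{q,\eta}]=a/\sqrt\eta$, and \eqref{eq:Jt} reduces to \eqref{eq:OLS}.

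\begin{proof}
\textit{Step 1: Duality.}
By contraction, the rate function is the infimum of \eqref{eq:Ibar} under the constraint $Q_{11}=t$. Fix $\beta$ and let $\mathcal L=\mathcal E+\eta(Q_{11}-t)/(2\beta^2)$. This function is continuous and concave in $(\ln a,q,\eta)$. It is convex in the admissible pair $(\mu,Q)$, and its extension by $+\infty$ to $\mathcal X_f$ is lower semi-continuous by Lemma \ref{lem:vol}.

For $a=q=\eta=1$, its sublevel sets are compact. Indeed, admissible pairs satisfy $\operatorname{Tr}Q\le C(1+Q_{11}+2Q_{12}+Q_{22})$ and $\hh(\mu)\le C+\frac12\ln(1+\operatorname{Tr}Q)$. We apply Sion's theorem on an increasing sequence of closed balls in $(\ln a,q,\eta)$, centered at $(0,1,1)$. A decreasing sequence of non-empty compact sublevel sets has a common point, so we obtain $\inf\sup\mathcal L=\sup\inf\mathcal L$ over the whole space.

It remains to see that $\inf\mathcal L$ is the expression in braces in \eqref{eq:Jt}. If the linear form $Q\mapsto Q_{22}+2qQ_{12}+\eta Q_{11}$ takes a negative value on $\mathcal C_f$, both are $-\infty$. Otherwise we may take $Q=Q_\mu$. One inequality is then given by \eqref{eq:gibbs}. The other follows by restricting the Gibbs law to $\{|u|\le K\}$ and letting $K\to\infty$, by monotone convergence.

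\step{Step 2: Zeros.}
Fix $\beta$ and take $a=\beta\sqrt{\delta/(\sigma^2+t)}$, $q=a$ and $\eta=a^2$. Then $Z[V_{q,\eta}]=1$, and the braces in \eqref{eq:Jt} equal $-\frac\delta2\ln(\sigma^2+t)$. Near this point $|\ln Z|\le C(1+\xi^2)$, so the braces are finite and differentiable. By concavity, this point attains the supremum if and only if the gradient vanishes, that is
\[
\E[x^2]=t,\qquad a=\delta-\kappa,\qquad\beta^2+\E[xs]=a\sigma^2 .
\]
Here $x=P_{f/a}(Y)-\xi$, $s=\beta H-ax$ and $\kappa=\E[P'_{f/a}(Y)]$. Gaussian integration by parts gives $\E[xs]=\beta^2\kappa/a-a\E[x^2]$, so the third equation follows from the first two. To conclude, we note that the infimum over $\beta$ is attained whenever it is finite, because $I$ has compact sublevel sets.
\end{proof}

\subsection{The Lasso}

We now take $f=\lambda|\cdot|$ with $\lambda>0$. Then $D=\mathbf 1_{\{|u|>\lambda\}}$, and $\mathcal C_f$ consists of the non-negative multiples of $(1,0)^{\otimes2}$. For $q>0$,
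\begin{equation}\label{eq:Z0}
\sqrt{2\pi}\,\beta\,Z[V_{q,0}](\xi)=\int_{-\lambda}^\lambda e^{-\frac{s^2}{2\beta^2}}\cosh\frac{qs\xi}{\beta^2}\,\dd s+\frac{2a\beta^2}{q\lambda}\,e^{-\frac{\lambda^2}{2\beta^2}}\cosh\frac{q\lambda\xi}{\beta^2}.
\end{equation}

\begin{corollary}\label{cor:cond}
The number
\[
k_\star=\min_{\beta>0}\ \max_{a,q>0}\Bigl\{k(\beta,a,q)-\int\ln Z[V_{q,0}]\,\dd\rho\Bigr\}
\]
is well defined. There is $t_c<\infty$ such that, for all $t\ge t_c$,
\[
\lim_{p\to\infty}-\frac1p\ln\PP(\Err_p\ge t)=J(t)=\frac\delta2\ln(\sigma^2+t)+k_\star .
\]
Moreover, for all $t\ge t_c$ and all $K,\varepsilon>0$,
\[
\lim_{p\to\infty}\PP\Bigl(\frac1p\sum_jx_j^2\,\mathbf 1_{\{|x_j|>K\}}\ge t-t_c-\varepsilon\ \Big|\ \Err_p\ge t\Bigr)=1 .
\]
\end{corollary}

\begin{proof}
\textit{Step 1: The extrema are attained.}
Let $F(\beta,a,q)$ be the expression in braces, and let $\delta_1=\min(\delta,1)/2$. For $\beta$ in a compact subset of $(0,\infty)$, \eqref{eq:Z0} gives $Z\ge C^{-1}(1+a/q)\ge C^{-1}(a/q)^{\delta_1}$. Hence
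\[
F\le C+(\delta-\delta_1)\ln a-a+\delta_1\ln q+q-C^{-1}q^2 .
\]
Since $F$ is strictly concave in $(\ln a,q)$, it has a unique maximizer $(a_\beta,q_\beta)$, which is continuous in $\beta$. Call $F^*(\beta)$ the maximum. For $a=1$ and $q=\beta^2/\sigma^2$, \eqref{eq:Z0} gives $Z\le Ce^{\lambda|\xi|/\sigma^2}$ for all $\beta$, so that $F^*(\beta)\ge\beta^2/(2\sigma^2)-\delta\ln\beta-C$. Thus the set $\mathcal B$ of minimizers of $F^*$ is non-empty and compact.

Let $\mu_\beta$ be the Gibbs law $\mu[V_{q,0}]$ for $(a,q)=(a_\beta,q_\beta)$. Under $\mu_\beta$, the variable $|\xi+x|$ is either $0$ or exponentially distributed with mean $\beta^2/(q_\beta\lambda)$. Therefore $t_c\coloneqq\sup_{\beta\in\mathcal B}\int x^2\dd\mu_\beta$ is finite.

\step{Step 2: The optimal states.}
For admissible pairs, $Q_{12}$ and $Q_{22}$ are determined by $\mu$, so $\mathcal E$ does not depend on $Q$. By \eqref{eq:gibbs},
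\[
\sup_{a,q}\mathcal E\ge F^*(\beta)+\HH(\mu|\mu_\beta).
\]
Equality holds for $\mu=\mu_\beta$, because $\mathcal E$ and $F$ then have the same gradient at $(a_\beta,q_\beta)$, namely $0$. Consequently, for $t\ge t_c$, the minimum of $I$ on $\{Q_{11}\ge t\}$ is $\frac\delta2\ln(\sigma^2+t)+k_\star$. All minimizers satisfy $Q_{11}=t$ and $\mu=\mu_\beta$ with $\beta\in\mathcal B$. The minimum is continuous in $t$, which gives the first limit.

The closed set $\{Q_{11}\ge t,\ \int\min(x^2,K^2)\dd\mu\ge t_c+\varepsilon\}$ contains no minimizer. By Theorem \ref{thm:main}, its conditional probability tends to $0$, which gives the second limit.
\end{proof}

We turn to the optimal cost. For $\tau\in\R$, $\beta>0$ and $a>\max(0,\tau\beta^2)$, we set $q=a-\tau\beta^2$ and
\begin{align*}
M_{a,\beta}(\xi,H)&=\min_{x\in\R}\Bigl\{\lambda|\xi+x|+\frac a2x^2-\beta Hx\Bigr\},\\
L_\tau(a,\beta)&=\frac\delta2\ln\frac aq+\frac\tau2(q\sigma^2-\beta^2)-\int\ln\Bigl(\int e^{-\tau M_{a,\beta}(\xi,H)}\gamma(\dd H)\Bigr)\rho(\dd\xi).
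\end{align*}

\begin{corollary}\label{cor:cost}
For every $\tau>-1/\sigma^2$ with $\tau\ne0$,
\[
\lim_{p\to\infty}-\frac1p\ln\E\bigl[e^{-\tau p\Phi_p}\bigr]=\min\bigl\{L_\tau(a,\beta):\nabla L_\tau(a,\beta)=0\bigr\}.
\]
\end{corollary}

\begin{proof}
\textit{Step 1: Varadhan's lemma.}
The function $\Phi(\m)=\beta^2/2+\lambda\int|\xi+x|\dd\mu$ is continuous on the closed set $\{\int(\xi^2+x^2)\dd\mu\le C+Q_{11}\}$, which contains $\M_p$ on $\Omega_p$. By Step 1 of the proof of Theorem \ref{thm:main}, $\Phi_p$ is exponentially equivalent to $\Phi(\M_p)$. Testing \eqref{P} with $\theta=\xi$ gives $0\le p\Phi_p\le\sigma^2|w|^2/2+\lambda|\xi|_1$. Varadhan's lemma \cite[Theorem 4.3.1]{DZ} therefore applies for all $\tau>-1/\sigma^2$, and the limit equals the finite number $\inf(I+\tau\Phi)$. Using this for a slightly larger multiple of $\tau$, we get $I+\tau\Phi\ge C^{-1}I-C$. So the infimum is attained.

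\step{Step 2: First order conditions.}
By \eqref{eq:Ibar}, a minimizer satisfies $Q=Q_\mu$. Let $\kappa=\int D\,\dd\mu$, so that $\Lambda_\mu(a)=\kappa\ln a$. The supremum over $a$ in \eqref{eq:Ibar} forces $\kappa\le\delta$ and produces the term $(\delta-\kappa)\ln(\delta-\kappa)-(\delta-\kappa)$. Suppose that $\kappa=\delta$. Mixing $\mu$ with a fraction $\varepsilon$ of an admissible law carried by $\{D=0\}$ would change the criterion by at most $\delta\varepsilon\ln\varepsilon+O(\varepsilon)<0$. Hence $\kappa<\delta$.

Near the minimizer, the criterion is thus the sum of the convex function $-\hh(\mu)$ and of a smooth function of $\beta$ and of finitely many integrals against $\mu$. It follows that $\mu$ also minimizes the criterion in which the smooth part is linearized. By \eqref{eq:gibbs}, $\mu=\mu[V]$ with $V=\tau\lambda|\xi+x|+V_{q,\eta}$, where for the moment $a,q,\eta$ are defined by
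\begin{equation}\label{eq:EL}
a=\delta-\kappa,\qquad q\sigma^2=\beta^2+Q_{12},\qquad\eta\alpha^2=\delta\beta^2 .
\end{equation}
The vanishing of the derivative in $\beta$ reads $Q_{22}+qQ_{12}=\beta^2(\tau\beta^2+1-\delta+q)$.

\step{Step 3: Integration by parts.}
Given $\xi$, the variable $z=s+ax$ has a density proportional to $e^{-V}$. Also $\dd x/\dd z=D/a$, $\dd s/\dd z=1-D$ and
\[
\beta^2\frac{\dd V}{\dd z}=s+qx+D(\varepsilon_1s+\varepsilon_2x),\qquad\varepsilon_1=\frac{q+\tau\beta^2}a-1,\qquad\varepsilon_2=\frac\eta a-q .
\]
Integration by parts gives $\int x\frac{\dd V}{\dd z}\dd\mu=\kappa/a$ and $\int s\frac{\dd V}{\dd z}\dd\mu=1-\kappa$. By Step 2, these identities become
\[
\int Dx(\varepsilon_1s+\varepsilon_2x)\,\dd\mu=\varepsilon_2\alpha^2,\qquad\int Ds(\varepsilon_1s+\varepsilon_2x)\,\dd\mu=-\varepsilon_1a\beta^2 .
\]
We multiply them by $\varepsilon_2$ and $\varepsilon_1$ respectively and subtract. This yields
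\[
\varepsilon_2^2\Bigl(\alpha^2-\int Dx^2\dd\mu\Bigr)+\varepsilon_1^2\Bigl(a\beta^2+\int Ds^2\dd\mu\Bigr)=0 .
\]
Both brackets are positive, so $q=a-\tau\beta^2$ and $\eta=aq$. In particular $q>0$. With $H=z/\beta$, we then have $V=H^2/2+\tau M_{a,\beta}(\xi,H)$. Inserting \eqref{eq:gibbs} and \eqref{eq:EL} in \eqref{eq:Ibar}, we find $\bar I+\tau\Phi=L_\tau(a,\beta)$.

\step{Step 4: Conclusion.}
Take now any $(a,\beta)$ in the domain of $L_\tau$. Let $q=a-\tau\beta^2$, $\eta=aq$, $\mu=\mu[V]$ and $Q=Q_\mu$. Since $\partial_aM_{a,\beta}=x^2/2$ and $\partial_\beta M_{a,\beta}=-Hx$,
\[
\partial_aL_\tau=\frac\tau2\Bigl(\alpha^2-\frac{\delta\beta^2}{aq}\Bigr),\qquad\partial_\beta L_\tau=\frac\tau\beta\Bigl(\frac{\delta\beta^2}q-a\alpha^2+q\sigma^2-\beta^2-Q_{12}\Bigr).
\]
So $(a,\beta)$ is critical if and only if the last two equations of \eqref{eq:EL} hold. In particular, the minimizer of Step 2 gives a critical point. Conversely, at any critical point the first integration by parts reads $Q_{12}+qQ_{11}=\beta^2\kappa/a$, which implies $a=\delta-\kappa$. Then $(a,q)$ attains the supremum in \eqref{eq:Ibar}, and $L_\tau(a,\beta)=\bar I+\tau\Phi\ge\min(I+\tau\Phi)$.
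\end{proof}

\paragraph{Perspectives.}
Our proof needs $\sigma>0$. When $\sigma=0$, the solution of \eqref{Opt} lies on the set $\{\psi\cdot r+x\cdot s=0\}$, and Lemma \ref{lem:KR} no longer applies. We do not treat this case, nor the multi-index and non-convex models covered by the upper bound of \cite{AMS}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Subsection \ref{sec:law} estimates the density of the solution of \eqref{Opt}. Subsections \ref{sec:upper} and \ref{sec:lower} prove the two inequalities in \eqref{eq:local}.

\subsection{The law of the solution}\label{sec:law}

Through \eqref{eq:minty}, the vectors $x,s,r,\psi$ and the state \eqref{eq:state} are functions of $z=(u,v)\in\R^p\times\R^n$. The system \eqref{Opt} becomes $F(z)=0$, where
\[
F(z)=(s-A^\top\psi,\ r+Ax-\sigma w).
\]
Let $U$ be the open set $\{\psi\ne0\}$. For $z\in U$, the Gaussian vector $F(z)$ is non-degenerate because $\sigma>0$. We call $\phi(z)$ its density at $0$.

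\begin{lemma}\label{lem:KR}
Almost surely, if $F$ has a zero in $U$, then it has no other zero. The probability that $F$ has a zero in a Borel set $B\subset U$ is $\int_B\varrho(z)\,\dd z$, where
\[
\varrho(z)=\phi(z)\,\E\bigl[|\det\nabla F(z)|\ \big|\ F(z)=0\bigr].
\]
\end{lemma}

\begin{proof}
Write $F(z)=g(z)-L_z\omega$, where $\omega=(\sqrt pA,w)$ is a standard Gaussian vector and $g$ and $L$ are Lipschitz in $z$. Fix $z_0\in U$, let $N=(\ker L_{z_0})^\perp$, and split $\omega=\omega_1+\omega_2$ along $N\oplus N^\perp$. For $z$ near $z_0$, the restriction $L_z|_N$ is invertible, and $F(z)=0$ means
\[
\omega_1=\Xi(z)\coloneqq(L_z|_N)^{-1}\bigl(g(z)-L_z\omega_2\bigr).
\]
Let $B$ be contained in a small ball around $z_0$, and let $\gamma_N$ be the density of $\omega_1$. By the area formula for Lipschitz maps \cite[Section 3.3]{EG}, the expected number of zeros in $B$ given $\omega_2$ is
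\[
\int_B\gamma_N(\Xi(z))\,|\det\nabla\Xi(z)|\,\dd z=\int_B\frac{\gamma_N(\Xi(z))}{|\det L_z|_N|}\,|\det\nabla F(z)|\Big|_{\omega_1=\Xi(z)}\dd z .
\]
The fraction is the conditional density of $F(z)$ at $0$ given $\omega_2$. Averaging over $\omega_2$, we see that the expected number of zeros in $B$ is $\int_B\varrho$. This extends to all Borel sets $B\subset U$ by additivity.

Since $\varrho$ is locally bounded, $F$ has almost surely at most countably many zeros in $U$. On the other hand, the pairs $(x,\psi)$ solving \eqref{Opt} are the saddle points of the convex--concave function
\[
\psi\cdot(\zeta+\sigma w-Ax)-\sum_i\ell^*(\psi_i)+\sum_jf(\xi_j+x_j),
\]
where $\ell^*$ is the convex conjugate of $\ell$. They form a convex set, on which $z$ is an affine function of $(x,\psi)$. The zero set of $F$ is therefore convex. If it meets $U$ in a non-empty countable set, it is a single point.
\end{proof}

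For $S\subset\{1,\dots,p\}$ and $T\subset\{1,\dots,n\}$, we introduce the weights
\[
W_S(u)=\prod_{j\in S}D_j\prod_{j\notin S}(1-D_j),\qquad W'_T(v)=\prod_{i\in T}E_i\prod_{i\notin T}(1-E_i).
\]
In the next statement $\alpha^2=\sigma^2+|x|^2/p$ and $\beta^2=|\psi|^2/p$. We let $\mathcal G_p$ be the function \eqref{eq:G} with $n/p$ in place of $\delta$, evaluated at $(Q_p,R_p)$, and we let $\mathcal N_p$ be the sum of its four non-logarithmic terms.

\begin{proposition}\label{prop:density}
For almost every $z\in U$,
\[
\frac\sigma\alpha\sum_{k\ge0}\frac{k!}{p^k}\sum_{|S|=|T|=k}W_SW'_T\frac{|\psi_{T^c}|^2}{|\psi|^2}\ \le\ e^{p\mathcal G_p}\varrho(z)\ \le\ \frac\alpha\sigma(1+2p\mathcal N_p)^2\sum_{k\ge0}\frac{k!}{p^k}\sum_{|S|=|T|=k}W_SW'_T .
\]
\end{proposition}

\begin{proof}
\textit{Step 1: The Jacobian.}
We regard $D$ and $E$ as diagonal matrices. Each column of $\nabla F$ is a convex combination of the corresponding columns of the identity and of $\left(\begin{smallmatrix}0&-A^\top\\A&0\end{smallmatrix}\right)$. The principal minor of the latter matrix indexed by $(S,T)$ is $(\det A_{TS})^2$ if $|S|=|T|$, and $0$ otherwise. By multilinearity,
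\begin{equation}\label{eq:jac}
\det\nabla F=\det\begin{pmatrix}1-D&-A^\top E\\AD&1-E\end{pmatrix}=\sum_{|S|=|T|}W_SW'_T\,(\det A_{TS})^2 .
\end{equation}

\step{Step 2: Gaussian conditioning.}
Let $\tilde A=(A,w/\sqrt p)$, $\tilde x=(-x,\sigma\sqrt p)$ and $\tilde s=(s,(\psi\cdot r+x\cdot s)/(\sigma\sqrt p))$. Then $F(z)=0$ is equivalent to $\tilde A\tilde x=r$ and $\tilde A^\top\psi=\tilde s$. Let $\Pi_1$ and $\Pi_2$ be the orthogonal projections onto $\psi^\perp$ and $\tilde x^\perp$. Given $F(z)=0$, the matrix $\tilde A$ has the law of $M+\Pi_1B\Pi_2$, where $B$ has independent $\mathcal N(0,1/p)$ entries and
\[
M=\frac{r\tilde x^\top}{|\tilde x|^2}+\frac{\psi\tilde s^\top\Pi_2}{|\psi|^2},\qquad|M|^2=\frac{|r|^2}{|\tilde x|^2}+\frac{|\tilde s|^2}{|\psi|^2}-\frac{(\psi\cdot r)^2}{|\psi|^2|\tilde x|^2}=2\mathcal N_p .
\]
The covariance of $F(z)$ has diagonal blocks $\beta^2I_p$ and $\alpha^2I_n$ and off-diagonal block $-x\psi^\top/p$. Its determinant is $\beta^{2p}\alpha^{2n}\sigma^2/\alpha^2$. As $M$ is the solution of least norm of the constraints, the exponential factor in $\phi(z)$ is $e^{-p|M|^2/2}$. Hence $\phi(z)=(\alpha/\sigma)e^{-p\mathcal G_p}$.

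\step{Step 3: The minors.}
Let $|S|=|T|=k$. Conditionally, $A_{TS}$ has the law of $M_{TS}+\Sigma_1^{1/2}B'\Sigma_2^{1/2}$, where $B'$ is a $k\times k$ matrix with independent $\mathcal N(0,1/p)$ entries and
\[
\Sigma_1=I_k-\frac{\psi_T\psi_T^\top}{|\psi|^2},\qquad\Sigma_2=I_k-\frac{x_Sx_S^\top}{|\tilde x|^2}.
\]
After orthogonal changes of bases, $\Sigma_1$ and $\Sigma_2$ are diagonal with entries $l_i,l'_j\in[0,1]$, and $M_{TS}$ becomes a matrix $M'$ of rank at most $2$ with $|M'|\le|M|$. The determinant is a sum of orthogonal monomials in the entries of $B'$, whence
\[
\E\bigl[(\det A_{TS})^2\,\big|\,F(z)=0\bigr]=\sum_{m=0}^k\frac{m!}{p^m}\sum_{|K|=|K'|=m}(\det M'_{K^c,K'^c})^2\prod_{i\in K}l_i\prod_{j\in K'}l'_j .
\]
The term $m=k$ equals $k!\,p^{-k}\det\Sigma_1\det\Sigma_2$, with $\det\Sigma_1=|\psi_{T^c}|^2/|\psi|^2$ and $\det\Sigma_2\ge\sigma^2/\alpha^2$. Only the terms $m\ge k-2$ can be non-zero, so the sum is at most $k!\,p^{-k}(1+p|M|^2+p^2|M|^4)$. We insert these two bounds in \eqref{eq:jac}.
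\end{proof}

\subsection{Upper bound}\label{sec:upper}

The next lemma is stated for the penalty. It holds for the loss as well, with $n$ in place of $p$.

\begin{lemma}\label{lem:vol}
Let $g$ be a bounded Borel function of $u$. Set $\hh_g(\mu,Q)=\hh(\mu)+\int g\,\dd\mu$ for admissible pairs, and $\hh_g=-\infty$ elsewhere. Then $\hh_g$ is upper semi-continuous on $\mathcal X_f$. Moreover, with $O$ running over the neighborhoods of $(\mu,Q)$,
\[
\inf_O\limsup_{p\to\infty}\frac1p\ln\int_{\{u\in\R^p:\,(\mu_p,Q_p)\in O\}}e^{\sum_jg(u_j)}\,\dd u\le\hh_g(\mu,Q).
\]
\end{lemma}

\begin{proof}
\textit{Step 1: Limit points.}
Let $(\mu,Q)$ be the limit of a sequence $(\mu^k,Q^k)$ of admissible pairs, or of empirical pairs with $p\to\infty$. The second moments of $\mu^k$ are bounded, so $\mu$ has first marginal $\rho$ and a finite second moment. We claim that $Q-Q_\mu\in\mathcal C_f$.

Choose $K$ with $\mu(|u|=K)=0$. As $\xi^2$ is uniformly integrable, the integral of $(x,s)^{\otimes2}$ over $\{|u|\le K\}$ passes to the limit. On $\{|u|>K\}$ we have $(x,s)=u\,(d,1-d)+O(|\xi|)+o_K(1)|u|$, where $d=d(u)$ is a limit point of $P_f(u)/u$. The integral of $\xi^2$ over this set is $o_K(1)$, uniformly in $k$. Hence $Q-\int_{\{|u|\le K\}}(x,s)^{\otimes2}\dd\mu$ is within $o_K(1)$ of $\mathcal C_f$, and the claim follows.

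\step{Step 2: Entropy.}
If $(\mu,Q)$ is not such a limit, both assertions are trivial. Otherwise, we work in a neighborhood where the admissible and empirical pairs satisfy $\int u^2\le C$. Let $\varpi_\varepsilon=Z_\varepsilon^{-1}e^{g(u)-\varepsilon u^2}\dd u$ be a probability measure. For $\mu'$ with first marginal $\rho$,
\[
\hh(\mu')+\int g\,\dd\mu'=-\HH(\mu'|\rho\otimes\varpi_\varepsilon)+\ln Z_\varepsilon+\varepsilon\int u^2\dd\mu',
\]
and the last term lies in $[0,\varepsilon C]$. Since the relative entropy is lower semi-continuous and $\varepsilon$ is arbitrary, $\hh_g$ is upper semi-continuous. The integral in the statement is at most $e^{\varepsilon Cp}Z_\varepsilon^p\,\varpi_\varepsilon^{\otimes p}((\mu_p,Q_p)\in O)$. The second assertion follows from Sanov's upper bound and the same identity.
\end{proof}

\begin{proposition}\label{prop:upper}
The first inequality in \eqref{eq:local} holds at every state with $\beta>0$.
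\end{proposition}

\begin{proof}
Fix $a,\varepsilon,L>0$. We have
\[
\sum_{|S|=k}W_S\le a^{-k}\prod_j(1-D_j+aD_j),\qquad\frac{k!}{(pa)^k}=\int_0^\infty b^k\,pa\,e^{-pab}\,\dd b .
\]
Also, $\sum_Tb^{|T|}W'_T=\prod_i(1-E_i+bE_i)$ is non-decreasing in $b$. Splitting the integral at the multiples of $\varepsilon$, we get
\[
\sum_k\frac{k!}{p^k}\sum_{|S|=|T|=k}W_SW'_T\le\prod_j(1-D_j+aD_j)\sum_{l\ge1}e^{-pa(l-1)\varepsilon}\prod_i(1-E_i+l\varepsilon E_i).
\]
The last product is at most $(1+l\varepsilon)^n$. So there is $l_0$ such that the terms $l>l_0$ add up to at most $e^{-Lp}$ for large $p$.

Near $\m$, the prefactor in Proposition \ref{prop:density} is polynomial in $p$, and $\mathcal G_p$ converges uniformly to the continuous function $\mathcal G$. We integrate over a product neighborhood and apply Lemma \ref{lem:vol} in $u$ and in $v$, to each term $l\le l_0$ and to the remainder. If $\m$ is not admissible, the resulting exponent is $-\infty$. Otherwise it is at most
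\[
-\mathcal G(Q,R)+\hh(\mu)+\delta\hh(\nu)+\max\bigl(\Psi(a)+a\varepsilon,\ \Lambda_\mu(a)-L\bigr).
\]
We let $L\to\infty$ and $\varepsilon\to0$, take the infimum over $a$, and use Lemma \ref{lem:second}.
\end{proof}

\subsection{Lower bound}\label{sec:lower}

We encode the sets $S$ and $T$ by marks $\iota\in\{0,1\}$. Let $\mathfrak m_f$ be the measure on $\R\times\{0,1\}$ equal to $D\,\dd u$ on $\{\iota=1\}$ and to $(1-D)\,\dd u$ on $\{\iota=0\}$. Then $W_S\,\dd u$ is the restriction of $\mathfrak m_f^{\otimes p}$ to the marks $\mathbf 1_S$. We define $\mathfrak m_\ell$ in the same way from $E$.

A \emph{marked law} $\bar\mu$ is a law for $(\xi,u,\iota)$ with first marginal $\rho$, a finite second moment and a finite entropy
\[
\hh(\bar\mu)=-\int\ln\frac{\dd\bar\mu}{\dd(\rho\otimes\mathfrak m_f)}\,\dd\bar\mu .
\]
Marked laws $\bar\nu$ for $(\zeta,v,\iota)$ are defined likewise. We write $\kappa_1=\bar\mu(\iota=1)$ and $\kappa_2=\delta\bar\nu(\iota=1)$.

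\begin{lemma}\label{lem:marks}
Let $I(\m)<\infty$ and $\varepsilon>0$. There are marked laws $\bar\mu$ and $\bar\nu$, under which $u$ and $v$ are bounded, such that $|\kappa_1-\kappa_2|\le\varepsilon$ and
\begin{equation}\label{eq:marks}
\hh(\bar\mu)+\delta\hh(\bar\nu)+\kappa_2\ln\kappa_2-\kappa_2\ge\hh(\mu)+\delta\hh(\nu)+\inf\Psi-\varepsilon .
\end{equation}
Moreover, the laws $\mu',\nu'$ obtained by forgetting the marks are such that $(\mu',Q_{\mu'},\nu',Q_{\nu'})$ is within distance $\varepsilon$ of $\m$.
\end{lemma}

\begin{proof}
\textit{Step 1: Choice of the marks.}
We extend $\Lambda_\nu$ to $b=0$ by monotone convergence. It is either strictly concave or identically zero. Hence $\delta\Lambda_\nu(b)-ab$ has a unique maximizer $b=b(a)\ge0$, and $\Psi$ is differentiable with $\Psi'(a)=\Lambda'_\mu(a)-b(a)$.

We mark $\mu$ by setting $\iota=1$ with conditional probability $aD/(1-D+aD)$, and we mark $\nu$ with conditional probability $bE/(1-E+bE)$. If $b=0$, then $\Lambda_\nu(0)$ is finite and the latter probability is $0$ almost surely. With this choice $\kappa_1=a\Lambda_\mu'(a)$, and $\kappa_2=ab$ by optimality of $b$. Furthermore,
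\[
\hh(\bar\mu)=\hh(\mu)+\Lambda_\mu(a)-\kappa_1\ln a,\qquad\delta\hh(\bar\nu)=\delta\hh(\nu)+\delta\Lambda_\nu(b)-\kappa_2\ln b,
\]
with $0\ln0=0$. The left-hand side of \eqref{eq:marks} is thus $\hh(\mu)+\delta\hh(\nu)+\Psi(a)-(\kappa_1-\kappa_2)\ln a$.

By Lemma \ref{lem:second}, $\Psi$ is bounded from below. We let $a$ minimize $\Psi(a)+\varepsilon'\ln^2a$. Then $\kappa_1-\kappa_2=a\Psi'(a)=-2\varepsilon'\ln a$, so \eqref{eq:marks} holds even without the term $-\varepsilon$. Since $\varepsilon'\ln^2a\le\Psi(1)-\inf\Psi$, we have $|\kappa_1-\kappa_2|\le\varepsilon/2$ for small $\varepsilon'$.

\step{Step 2: Bounded support.}
We modify $\bar\mu$; the law $\bar\nu$ is treated in the same way. For $t\in\R$, let $\varpi_t$ be the restriction of $\mathfrak m_f$ to $[t,t+1]\times\{0,1\}$, which is a probability measure. We replace the part of $\bar\mu$ carried by $\{|u|>K\}$ with the product of its first marginal and $\varpi_0$. As $K\to\infty$, the new law converges to $\bar\mu$, together with its second moments. Its density $g_K$ converges almost everywhere to the density $g$ of $\bar\mu$, and $g_K\le\tilde g\coloneqq g+\mathbf 1_{[0,1]}(u)$. Since $\tilde g\ln^+\tilde g$ is integrable, Fatou's lemma applied to $-g_K\ln g_K$ shows that the lower limit of the entropies is at least $\hh(\bar\mu)$.

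Next, write $Q-Q_\mu=\sum_lc_l\,(d_l,1-d_l)^{\otimes2}$ as a finite sum with $c_l\ge0$. Choose $t_l$ with $|t_l|\to\infty$ and $P_f(t_l)/t_l\to d_l$. We mix the truncated law with the laws $\rho\otimes\varpi_{t_l}$, which have entropy $0$, giving them the weights $c_l/t_l^2$. In the limit, this adds $Q-Q_\mu$ to the second moments and changes neither the weak limit nor $\kappa_1$. By concavity, no entropy is lost in the limit.
\end{proof}

\begin{proposition}\label{prop:lower}
The second inequality in \eqref{eq:local} holds at every state.
\end{proposition}

\begin{proof}
We may assume $I(\m)<\infty$. To use Proposition \ref{prop:density}, we must have $|S|=|T|$ exactly and keep $|\psi_{T^c}|$ away from $0$. We set aside a small fraction of the coordinates for this purpose.

\step{Step 1: Spare coordinates.}
Let $r_0$ be the minimizer of $\ell$, and let $B_0=\{v:P_\ell(v)\in[r_0+1,r_0+2]\}$. This set is bounded and $\mathfrak m_\ell(B_0\times\{0\})=1$. On $B_0$ we have $\psi\ge\ell(r_0+1)-\ell(r_0)>0$. As $\ell$ is not affine, there is also a bounded set $B_1$ with $\mathfrak m_\ell(B_1\times\{1\})>0$.

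Similarly, $\mathfrak m_f$ charges the mark $1$ because $f$ is finite on an interval. If $\delta\le1$, then $f$ is not affine and $\mathfrak m_f$ also charges the mark $0$. We fix a bounded set $B$ on which these marks are charged. We let $\kappa_0=1$ if $\delta>1$ and $\kappa_0=\delta/2$ otherwise, so that $0<\kappa_0<\delta$.

Let $\eta>0$ be small. We declare $\lceil\eta p\rceil$ indices $j$ and $\lceil\eta n\rceil$ indices $i$ to be spare. We choose them evenly spaced after sorting $\xi$ and $\zeta$. The empirical laws of the remaining $\xi_j$ and $\zeta_i$ then still converge to $\rho$ and $\rho'$ in $W_2$.

\step{Step 2: Main coordinates.}
We apply Lemma \ref{lem:marks} with $\varepsilon=\eta^2$, and let $K$ bound $|u|$ and $|v|$. Consider the configurations of the non-spare coordinates which are bounded by $K$ and whose marked empirical laws lie in given neighborhoods of $\bar\mu$ and $\bar\nu$. We apply Sanov's lower bound to the normalized restrictions of $\mathfrak m_f$ and $\mathfrak m_\ell$ to $[-K,K]\times\{0,1\}$. It shows that the product measure of these configurations is at least
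\[
\exp\bigl(p(1-\eta)(\hh(\bar\mu)+\delta\hh(\bar\nu))+o(p)\bigr).
\]
If the neighborhoods are small and $p$ is large, the empirical second moments of these configurations are within $\eta^2$ of $Q_{\mu'}$ and $Q_{\nu'}$. Their numbers of marks $1$ are $(1-\eta)\kappa_2p+O(\eta^2p)$ on both sides.

\step{Step 3: Matching the marks.}
We give the mark $1$ to $\lceil\kappa_0\eta p\rceil$ of the spare indices $j$ and the mark $0$ to the others, and we let the spare $u_j$ range over $B$. To obtain $|S|=|T|$, we must give the mark $1$ to $\kappa_0\eta p+O(\eta^2p)$ of the $\delta\eta p+o(p)$ spare indices $i$. Since $0<\kappa_0<\delta$, this is possible for small $\eta$, and at least one spare index $i$ keeps the mark $0$. We let each spare $v_i$ range over $B_0$ or $B_1$ according to its mark. In total, the spare coordinates multiply the measure by at least $e^{-C\eta p}$, with $C$ independent of $\eta$.

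\step{Step 4: Conclusion.}
The sets $B,B_0,B_1$ do not depend on $\eta$, and $\xi^2$ and $\zeta^2$ are uniformly integrable. Hence, for large $p$, the states of all these configurations are within $o_\eta(1)$ of $\m$. For these configurations, $|\psi_{T^c}|^2/|\psi|^2\ge1/(Cp)$ and $k\coloneqq|S|=(\kappa_2+O(\eta))p$. Also, $k!\,p^{-k}\ge(k/(ep))^k$. By Proposition \ref{prop:density} and \eqref{eq:marks}, for every neighborhood $O$ of $\m$ and all small $\eta$,
\[
\liminf_{p\to\infty}\frac1p\ln\PP(\M_p\in O)\ge-\mathcal G(Q,R)+\hh(\mu)+\delta\hh(\nu)+\inf\Psi-o_\eta(1).
\]
By Lemma \ref{lem:second}, the right-hand side tends to $-I(\m)$ as $\eta\to0$.
\end{proof}

\appendix

\section{A priori estimates}\label{app}

\begin{lemma}\label{lem:apriori}
For every $L>0$ there is $K$ such that, for large $p$, the following holds with probability at least $1-e^{-Lp}$. The system \eqref{Opt} has a solution, and every solution satisfies
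\[
|x|+|s|+|r|+|\psi|\le K\sqrt p,\qquad|\psi|\ge\sqrt p/K .
\]
\end{lemma}

\begin{proof}
Let $\theta_0$ and $r_0$ be minimizers of $f$ and $\ell$. We may assume $f(\theta_0)=\ell(r_0)=0$. Set $\vartheta=\theta-\theta_0\mathbf 1$ and $\tilde y=y-A\theta_0\mathbf 1-r_0\mathbf 1$. By convexity and uniqueness of the minimizer, for each $\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{equation}\label{eq:coer}
|t-r_0|\le\varepsilon+C_\varepsilon\,\ell(t),\qquad t\in\R .
\end{equation}
The same holds for $f$ when $\delta\le1$. By Gaussian concentration, we may restrict ourselves to the event $\{\|A\|\le K_1,\ |w|\le K_1\sqrt p\}$ with $K_1=K_1(L)$. Below, constants may depend on $L$.

\step{Step 1: Nets.}
If $\delta>1$, let $\mathcal K_\eta$ be the unit ball of $\R^p$ and let $\delta'=1$. If $\delta\le1$, let $\mathcal K_\eta=\{|z|\le1,\ |z|_1\le\eta\sqrt p\}$ and $\delta'=\delta/2$. In the second case, each point of $\mathcal K_\eta$ is within $\sqrt\eta$ of its restriction to its $\lceil\eta p\rceil$ largest coordinates. In both cases, volume comparison shows that for each $\varepsilon\in(0,1)$ there is $\eta>0$ such that every subset of $\mathcal K_\eta$ contains an $\varepsilon$-net with at most $(6/\varepsilon)^{\delta'p}$ points.

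A standard Gaussian vector of $\R^n$ falls in a given $\ell_1$ ball of radius $\varepsilon n$ with probability at most $(2\pi)^{-n/2}(2\varepsilon n)^n/n!\le(3\varepsilon)^n$. Also, $|Az|_1\le K_1\sqrt n\,|z|$. Given $K_2$, a union bound over a net therefore shows that each of the two properties
\begin{align}
|Az|_1&\ge\varepsilon\sqrt p&&\text{for all }z\in\mathcal K_\eta\text{ with }|z|=1,\label{eq:net1}\\
|\tilde y-A\vartheta|_1&\ge\varepsilon p&&\text{for all }\vartheta\in K_2\sqrt p\,\mathcal K_\eta,\label{eq:net2}
\end{align}
fails with probability at most $(6/\varepsilon)^{\delta'p}(C\varepsilon)^n$. For \eqref{eq:net2} we condition on $A$ and use $\sigma>0$, and only there does $C$ depend on $K_2$. Since $\delta'<\delta$, this probability is smaller than any prescribed $e^{-L'p}$ when $\varepsilon$ is small.

\step{Step 2: Upper bounds.}
Fix $\varepsilon$ and $\eta$ for \eqref{eq:net1}. By \ref{A2}, the sum in \eqref{P} is at most $Cp$ at $\vartheta=0$. By \eqref{eq:coer}, any $\vartheta$ with a smaller or equal sum satisfies $|A\vartheta|_1\le Cp$, and also $|\vartheta|_1\le Cp$ when $\delta\le1$. If $|\vartheta|>K_2\sqrt p$ with $K_2$ large, then $\vartheta/|\vartheta|$ belongs to $\mathcal K_\eta$ and violates \eqref{eq:net1}. So this sublevel set is compact, \eqref{P} has a solution, and all solutions satisfy $|\vartheta|\le K_2\sqrt p$. The bounds on $x,r,\psi,s$ follow from \eqref{Opt} and \ref{A2}.

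\step{Step 3: Lower bound.}
With this $K_2$, fix new values of $\varepsilon$ and $\eta$ for \eqref{eq:net2}. Suppose that $|\psi|\le\varepsilon'\sqrt p$, so that $|s|\le K_1\varepsilon'\sqrt p$. By convexity,
\[
\sum_i\ell(\zeta_i+r_i)+\sum_jf(\theta_j)\le\psi\cdot(\tilde y-A\vartheta)+s\cdot\vartheta\le C\varepsilon'p .
\]
For small $\varepsilon'$, \eqref{eq:coer} then gives $|\tilde y-A\vartheta|_1<\varepsilon p$ and $\vartheta\in K_2\sqrt p\,\mathcal K_\eta$. This contradicts \eqref{eq:net2}.
\end{proof}

\end{document}
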